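# Failure of Preiss's density theorem under norms of any finite smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Densities are a basic tool for detecting rectifiability. By Preiss's theorem, a measure on Euclidean space whose $k$-density exists and is positive and finite almost everywhere is $k$-rectifiable. We show that in finite-dimensional normed spaces no finite order of smoothness of the norm is enough for this conclusion. For every $p$ and all large $k$, we construct a strictly convex norm of class $C^p$ and a purely $k$-unrectifiable measure whose $k$-density equals one almost everywhere. The same norms carry uniform measures that are flat at infinity and are supported on disconnected real-analytic manifolds.

## 1 Introduction

The masses of small balls have been used to detect geometric structure since the work of Besicovitch [3]. Let $\mathbb B$ be the closed unit ball of a finite-dimensional normed space. The *density problem* asks what can be said about a nonzero Radon measure $\mu$ for which

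$$0<\lim_{r\downarrow0}\frac{\mu(x+r\mathbb B)}{r^k}<\infty\qquad\text{for $\mu$-almost every }x.\tag{1}$$

For the Euclidean norm, Marstrand [11] proved that $k$ is an integer, and Preiss [16] proved that $\mu$ is $k$-rectifiable (see [4, 12] for expositions). The central step in Preiss's proof is that a uniform measure which is flat at infinity is flat. Pigati [15] recently gave a shorter proof of this step. Both proofs depend on the inner product.

Much less is known for other norms. Lorent proved that locally $2$-uniform measures in $\ell_\infty^3$ are rectifiable [9], and obtained Marstrand's theorem for polytope norms when $k\le2$ [10]. Del Nin and Merlo [5] proved Marstrand's theorem for every norm in the plane, and they describe the extension of Preiss's theorem to finite-dimensional Banach spaces as widely open. Wilson [17] treats sets of Hausdorff density one under strictly convex norms. There are also positive results in Heisenberg groups [13], and purely unrectifiable uniform measures exist in general metric spaces [2]. We know of no finite-dimensional counterexample in the literature.

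One might expect Preiss's theorem to survive once the unit sphere is strictly convex and has enough derivatives. In this paper we show that it does not, for any finite number of derivatives.

Our approach writes ball masses as kernel averages. If $\mathbb B=\{(s,x):|s|^2+\Psi(x)/M\le1\}$ with $s\in\mathbb R^{2M}$, then integrating out $s$ turns a ball mass into an average of the kernel $(1-\Psi/M)_+^M$. For large $M$ this kernel is close to $e^{-\Psi}$, whose averages over product sets factorize. We then replace a plane by a lattice of small spheres. For a suitable $\Psi$, the lattice creates an excess of mass at every radius. Splitting the spheres in additional directions creates a deficit, and the two can be made to cancel exactly. The spheres have tangent planes of the same kind as the original plane, so the replacement can be repeated.

Theorem 3.8 provides, for every $p$, a strictly convex $C^p$ norm with a non-flat uniform measure that is flat at infinity and has no singular points. In Theorem 3.10, we iterate this example and obtain a purely unrectifiable measure satisfying (1).

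Section 2 defines the norms and lists the conditions on their parameters. Section 3 contains the main results, and Section 4 discusses what remains open. Auxiliary lemmas and the remaining proofs are in the supplement that follows the references.

## 2 Framework and assumptions

A Radon measure $\mu$ is *$k$-uniform* if $r^{-k}\mu(x+r\mathbb B)$ takes one and the same positive value for all $x$ in its support and all $r>0$. It is *flat at infinity* if $r^{-k}\mu(r\,\cdot)$ converges weakly, as $r\to\infty$, to a multiple of Lebesgue measure on a $k$-plane. It is *purely $k$-unrectifiable* if it vanishes on every Lipschitz image of $\mathbb R^k$. A norm is $C^p$ if it is $C^p$ away from the origin.

Consider the space

$$X=(\mathbb R^4\times\mathbb R^4)^{2J}\times\mathbb R^N,$$

with coordinates $a_{ij},b_{ij}\in\mathbb R^4$ for $i\le J$, $j=1,2$, and $w_l\in\mathbb R$ for $l\le N$. We call the $w_l$ *labels*. For $a=(a',a'')\in\mathbb R^3\times\mathbb R$, put

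$$\varrho_i(a)=|a'|^2+\eta_i(a''),\qquad \eta_i(t)=t^2\,\theta\Big(v_i+\log\frac{2\rho}{|t|}\Big)^2,\qquad\eta_i(0)=0,$$

and define

$$\Psi(x)=\sum_{i,j}\big(\varrho_i(a_{ij})^{2q}+\varrho_i(b_{ij})^{2q}\big)^{1/4}+\sum_l|w_l|^{q_l}.\tag{2}$$

The function $\theta$ and all numerical parameters are restricted in Section 2.2. Given a positive integer $m$, let $M=m/2$ and

$$\mathbb B=\{(s,x)\in\mathbb R^m\times X:\ |s|^2+\Psi(x)/M\le1\}.\tag{3}$$

Our measures are built from a pair of spheres and a lattice:

$$\beta=\{b\in\mathbb R^4:\ |b'|=\rho,\ b''\in\{0,2\rho\}\},\qquad \mathcal L=\{(n,n')\in\mathbb Z^2\times\mathbb Z^2:\ n+n'\in L\mathbb Z^2\}.$$

Up to translation, $\beta$ is a spherical cross-section of the Kowalski–Preiss cone [8]. Unions of spheres of this kind were studied by Nimer [14]. We view $\mathbb Z^2$ inside the first two coordinates of $\mathbb R^4$ and set

$$\begin{aligned}
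\mathcal G&=\{x\in X:\ b=0,\ w=0,\ (a_{i1},a_{i2})\in e^{v_i}\mathcal L\text{ for all }i\},\\
\Sigma&=\{x\in X:\ a=0,\ b_{ij}\in e^{v_i}\beta,\ w_l\in\{0,e^{u_l}\}\text{ for all }i,j,l\}.
\end{aligned}$$

The lattice $\mathcal G$ spans a plane $V$ of dimension $d=4J$. The *cell* $\Sigma$ is a finite union of products of $2$-spheres, also of dimension $d$. Let $T=\mathcal G+\Sigma$, and let $\tau$ be the restriction of $\mathcal H^d$ to $T$.

### 2.1 Notation

The symbols $|\cdot|$, $B(x,r)$ and $\mathcal H^d$ refer to the Euclidean structure, and $\omega_m$ is the volume of the Euclidean unit ball of $\mathbb R^m$. A radius $r$ and its logarithm $u=\log r$ are used interchangeably. We write

$$I=[0.99,1.01],\qquad \kappa=\int_{\mathbb R^2}e^{-|x|^q}dx,\qquad S(u)=(2\rho/r)^q,$$

$$\chi_M(t)=(1-t/M)_+^M,\qquad\chi_\infty(t)=e^{-t}.$$

The letters $c,C$ denote positive constants that may change between occurrences. A function of $u$ and $\vartheta\in I$ is $O^*(W(u))$ if it and each of its partial derivatives in $(u,\vartheta)$ is bounded by $CW(u)$, where $C$ may depend on the derivative. If the function also depends on a complex parameter $z$, the bound is $C|z|^CW(u)$. We fix a smooth nondecreasing function $h$ with $h=0$ on $(-\infty,-1]$ and $h=1$ on $[0,\infty)$.

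### 2.2 Assumptions

An integer $p\ge2$ is fixed throughout.

**Assumption 1.** The integer $q$ satisfies $q\equiv1\pmod 4$ and $q\ge\max(9,p+1)$. We write $Q=q+2$.

**Assumption 2.** (i) $L$ and $\ell$ are positive integers, $0<\sqrt8\rho\le1/2$, and $(L/(8\pi\rho^2))^2=2^\ell$. (ii) $N=J\ell$ and $0=v_1\le\dots\le v_J$. The $u_l$ are real, and each $q_l$ is either equal to $Q$ or at least $Q+q$.

**Assumption 3.** (i) $\theta\in C^p(\mathbb R)$, and $|\theta-1|,|\theta'|,|\theta''|\le1/100$. (ii) $\theta^{(j)}(u)=O(e^{-qu})$ as $u\to\infty$, for $1\le j\le p$.

These are conditions on parameters that we are free to choose, and the theorems below are unconditional. Assumption 1 fixes the sign of the leading error in a lattice sum. Assumption 2 gives

$$\mathcal H^d(\Sigma)=2^N\prod_i(8\pi\rho^2e^{2v_i})^2=\prod_iL^2e^{4v_i},\tag{4}$$

which is the covolume of $\mathcal G$ in $V$. Hence $r^{-d}\tau(r\,\cdot)$ converges to $\mathcal H^d$ on $V$ as $r\to\infty$. Assumption 3 makes $\Psi$ convex and $C^p$.

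## 3 Main results

Section 3.1 computes kernel averages over $T$. In Section 3.2 we choose the scales and labels so that these averages are nearly constant for the kernel $e^{-\Psi}$. Section 3.3 makes them exactly constant for a compactly supported kernel, and Section 3.4 treats the density problem.

### 3.1 Derivations and bounds for kernel averages

Let $K=\chi_M\circ\Psi$. For a Radon measure $\sigma$ on $X$, define

$$F_\sigma(x,r)=r^{-d}\int K\Big(\frac{y-x}{r}\Big)d\sigma(y).$$

The first lemma uses the familiar representation of a power of a concave function as the section volume of a convex body (see e.g. [1]).

**Lemma 3.1.** *Under Assumptions 1–3, $\mathbb B$ is the unit ball of a strictly convex $C^p$ norm, and*

$$(\mathcal H^m\times\sigma)\big((s,x)+r\mathbb B\big)=\omega_m\,r^{m+d}F_\sigma(x,r).\tag{5}$$

*Proof of Lemma 3.1.* By Assumption 3(ii), $\theta$ has a limit at $+\infty$. For $j\le p$, the $j$th derivative of $\eta_i(t)-\theta(\infty)^2t^2$ is $O(|t|^{q+2-j})$ as $t\to0$, so $\eta_i\in C^p(\mathbb R)$. With $f=\theta^2$, Assumption 3(i) gives $\eta_i''=2f-3f'+f''\ge1$. Thus $\varrho_i$ is strictly convex, of class $C^p$, and comparable to $|a|^2$.

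The function $(t_1^{2q}+t_2^{2q})^{1/4}$ is convex and strictly increasing in each variable on $[0,\infty)^2$. Therefore each term of (2) is strictly convex in its own variables. The same function is smooth off the origin and homogeneous of degree $q/2$. So the derivatives of order $j\le p$ of a term in the first sum of (2) are $O(|(a,b)|^{q-j})$ near $(a,b)=0$. Since $q>p$ and $q_l>p$, we obtain $\Psi\in C^p$.

The function $|s|^2+\Psi(x)/M$ is even, strictly convex and coercive, and it vanishes at the origin. Its radial derivative is therefore positive on $\partial\mathbb B$, and the gauge of $\mathbb B$ is $C^p$ by the implicit function theorem. Identity (5) is Fubini's theorem. ∎

For $\vartheta\in I$, let $\Psi^\vartheta$ be the function (2) built from the constant function $\theta\equiv\vartheta$. If $x,y\in T$, then the coordinates $a_{ij}''$ of $y-x$ vanish, and its coordinates $b_{ij}''$ belong to $\{0,\pm2\rho e^{v_i}\}$. Consequently

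$$\Psi\Big(\frac{y-x}r\Big)=\Psi^{\theta(u)}\Big(\frac{y-x}r\Big).\tag{6}$$

This leaves one free number $\theta(u)$ at each radius. For $M\le\infty$ and $x\in T$, put

$$F_M(u,\vartheta)=r^{-d}\int\chi_M\Big(\Psi^\vartheta\Big(\frac{y-x}r\Big)\Big)d\tau(y),\qquad c_M=\int_V\chi_M(\Psi)\,d\mathcal H^d.$$

The constant $c_M$ does not depend on $\theta$. Our aim is to solve $F_M(u,\theta(u))=c_M$ for all $u$.

Let $U$ be uniform on $[0,1]$, let $\epsilon$ be an independent fair $\{0,1\}$ variable, and set $D_\vartheta=4\rho^2(U+\vartheta^2\epsilon)$. For $\operatorname{Re}\zeta>0$, $n\in\mathbb Z^2$ and $\omega\in\{0,\frac1L,\dots,\frac{L-1}L\}^2$, define

$$P_n(\zeta,\vartheta)=\mathbb E\exp\big(-\zeta(|n|^{4q}+D_\vartheta^{2q})^{1/4}\big),\qquad f_\omega=\sum_ne^{2\pi i\omega\cdot n}P_n,$$

$$A(\zeta,\vartheta)=\frac{\zeta^{4/q}}{\kappa^2}L^2\sum_{(n,n')\in\mathcal L}P_nP_{n'}=\frac{\zeta^{4/q}}{\kappa^2}\sum_\omega f_\omega^2.\tag{7}$$

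The two sums in (7) agree by orthogonality of characters. Exponential averages will play the role that Gaussian averages play in [7, 16].

**Lemma 3.2.** *Under Assumptions 1 and 2, $F_M$ does not depend on $x\in T$. Moreover, for $\operatorname{Re}z>0$,*

$$r^{-d}\int e^{-z\Psi^\vartheta((y-x)/r)}d\tau(y)=(\kappa z^{-2/q})^{2J}H_z(u,\vartheta),\qquad\int_Ve^{-z\Psi}d\mathcal H^d=(\kappa z^{-2/q})^{2J},$$

*where*

$$H_z(u,\vartheta)=\prod_{i=1}^JA\big(ze^{-q(u-v_i)},\vartheta\big)\prod_{l=1}^N\frac{1+\exp(-ze^{-q_l(u-u_l)})}2.\tag{8}$$

*Proof of Lemma 3.2.* Fix $b\in\beta$ and let $\tilde b$ be uniform on $\beta$. By Archimedes' formula for the area of a cap, $|b'-\tilde b'|^2$ is uniform on $[0,4\rho^2]$. Hence $|b'-\tilde b'|^2+\vartheta^2|b''-\tilde b''|^2$ has the law of $D_\vartheta$, whatever $b$ is. Under the uniform distribution on $\Sigma$, the coordinates $b_{ij}$ and $w_l$ are independent, and each label differs from that of $x$ with probability $1/2$. So the distribution of $\Psi^\vartheta((y-x)/r)$ under $\tau$ does not depend on $x$. Summing over $\mathcal G$ and using (4) gives the first formula. The second holds because $\Psi=\sum|a_{ij}|^q$ on $V$. ∎

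**Lemma 3.3.** *Let Assumption 1 hold and $\sqrt8\rho\le1/2$. For $\operatorname{Re}z\ge1/2$ and $r\ge1$,*

$$f_0(zr^{-q},\vartheta)=\kappa z^{-2/q}r^2+\gamma(\vartheta)zr^{-q}+O^*(r^{-2q}),\tag{9}$$

$$A(zr^{-q},\vartheta)=1+2\kappa^{-1}\gamma(\vartheta)z^{Q/q}r^{-Q}+O^*(r^{-Q-q}).\tag{10}$$

*Here $\gamma$ is smooth, $\gamma'<0$, and $\gamma=\gamma_0+O(\rho^q)$ with $\gamma_0>0$ depending only on $q$. The constants in (9) do not depend on $L$ or $\rho$.*

The next lemma shows that a single factor $A$ exceeds one at every radius. This is where the sum of squares in (7) is used.

**Lemma 3.4.** *There are $L,\rho,\ell$ satisfying Assumption 2(i) such that $\phi(u,\vartheta)=\log A(e^{-qu},\vartheta)$ has the following properties.*

*(i) $0<\phi(u,1)<\ell\log2$ for all $u$, and $\partial_u\phi(u,1)<0$ when $|u|$ is large.*

*(ii) $\partial_\vartheta\phi<0$ everywhere, $\gamma(1)>0$, and $\phi=2\kappa^{-1}\gamma(\vartheta)e^{-Qu}+O^*(e^{-(Q+q)u})$ for $u\ge0$.*

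*(iii) For $u\le0$, each derivative of $\phi$ is bounded by $Ce^{C|u|}$, and*

$$\phi(u,1)=\ell\log2+O^*\big(e^{-1.4^qS(u)}\big),\qquad-\partial_\vartheta\phi\ge c\,e^{-1.02^qS(u)}.$$

*Proof of Lemma 3.4.* We prove the bounds in (i) here and the remaining claims in the supplement. Take $\vartheta=1$ and $\zeta=r^{-q}$, and let $\rho$ be so small that $\gamma(1)\ge\gamma_0/2$. By (9), there is $r_1\ge1$, independent of $L$ and $\rho$, such that $f_0>\kappa r^2$ for $r\ge r_1$. The $f_\omega$ are real because $P_n=P_{-n}$. So (7) gives $A>1$ for $r\ge r_1$.

Since $D_1$ is uniform on $[0,8\rho^2]$,

$$P_0=\frac{\kappa r^2}{8\pi\rho^2}\,(1-t(r)),\qquad t(r)=\kappa^{-1}\int_{|x|>\sqrt8\rho/r}e^{-|x|^q}dx.\tag{11}$$

Thus $P_0/r^2$ decreases in $r$. Also $P_0\ge1/2$ at $r=r_1$, because $D_1\le1/4$. Keeping only $n=n'=0$ in (7) gives $A\ge(L/(2\kappa r_1^2))^2$ for $r\le r_1$. We fix $L>2\kappa r_1^2$, and then $A>1$ for all $r$.

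For the upper bound, note that $P_n\le e^{-|n/r|^q}$. For $r\le1$, it follows from (7) and (11) that

$$2^{-\ell}A=(1-t(r))^2+E(r),\qquad0\le E(r)\le C\rho^4r^{-4}e^{-r^{-q}},\tag{12}$$

where $E$ collects the terms with $(n,n')\ne0$. On the other hand, $t(r)\ge c\exp(-(3/(4r))^q)$ for $r\le 1$. These constants do not depend on $\rho$. So for small $\rho$ we have $E<t$, and hence $A<2^\ell$. For $r\ge1$ we have $A\le CL^2$, which is also less than $2^\ell$ for small $\rho$. We fix such a $\rho$ for which $\ell$ is an integer. ∎

The values of $q,L,\rho,\ell$ are now fixed.

### 3.2 Choice of scales and labels

The equation for $\theta(u)$ must have a solution that is close to one together with two derivatives. The following condition guarantees this.

**Definition 3.5.** A $C^3$ function $\Phi(u,\vartheta)$ is *balanced at $u$* if there are $0<\lambda\le\Lambda$ such that, at this $u$ and for all $\vartheta\in I$,

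$$-\partial_\vartheta\Phi\ge\lambda,\qquad|\partial^\alpha\partial_\vartheta\Phi|\le\Lambda\quad(|\alpha|\le2),\qquad|\partial_u^j\Phi(u,1)|\le\frac{\lambda^3}{2000\,\Lambda^2}\quad(j=0,1,2).$$

By Lemma A.2, such a function has a unique zero $\theta(u)\in I$, and $|\theta-1|,|\theta'|,|\theta''|\le1/200$ at $u$.

**Lemma 3.6.** *There are $J$, $(v_i)$ and $(u_l,q_l)$ satisfying Assumption 2(ii) such that $J^{-1}\log H_1$ is balanced at every $u\in\mathbb R$.*

Each label subtracts from $\log H_1$ a smooth decreasing step of height $\log2$. The function $\phi(\cdot,1)$ need not be monotone, but its average over a long range of translates is strictly decreasing. The proof spreads the $v_i$ over such a range and approximates the average by steps.

### 3.3 Uniform measures

We fix the parameters given by Lemma 3.6. It remains to pass from $\chi_\infty$ to $\chi_M$.

**Lemma 3.7.** *For every sufficiently large finite $M$, there is a function $\theta$ satisfying Assumption 3 such that $F_M(u,\theta(u))=c_M$ for all $u\in\mathbb R$.*

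**Theorem 3.8.** *For every $p\ge2$ there are integers $k_0,n_0$ with the following property. For each $k\ge k_0$, there is a strictly convex $C^p$ norm on $\mathbb R^{k+n_0}$ with a $k$-uniform measure that is flat at infinity and whose support is a real-analytic manifold with infinitely many components. Each component is a product of a linear space and $2$-spheres.*

*Proof of Theorem 3.8.* Put $n_0=\dim X-d$ and $m=k-d$. For large $k$, take $\theta$ from Lemma 3.7 and the norm from Lemma 3.1. By (6),

$$F_\tau(x,r)=c_M\qquad\text{for all }x\in T,\ r>0.\tag{13}$$

By (5), $\mathcal H^m\times\tau$ is $k$-uniform. Its support is $\mathbb R^m\times T$, and it is flat at infinity by (4). ∎

**Remark 1** (On the Euclidean case). For the Gaussian kernel, the excess of a lattice decays faster than every power of $r$, while splitting a plane into two sheets produces a deficit of order $r^{-2}$ (compare the examples in [15, Section 1]). These two effects cannot cancel. In (2), the excess comes from the singularity of $|a|^q$ at the origin and has order $r^{-q-2}$. The function $\Psi$ is so flat in the directions normal to $V$ that the deficit has the same order. This works for arbitrarily large $q$, which is why the norm can have arbitrarily many derivatives.

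### 3.4 The density problem

We keep the norm of Theorem 3.8. Let $X_a$ and $X_b$ be the subspaces of $X$ spanned by the $a$ coordinates and by the $b$ coordinates, respectively. Let $\mathcal O$ be the orthogonal group generated by rotations of the individual $a'_{ij}$ and $b'_{ij}$ and by the exchange $a\leftrightarrow b$. It preserves $\Psi$. Hence (13) also holds for every translate of $\varepsilon gT$, where $\varepsilon>0$ and $g\in\mathcal O$. Every tangent plane of $\Sigma$ has the form $gV$ with $g\in\mathcal O$.

A *configuration of type $a$* is a finite disjoint union $Y$ of translates of sets $\varepsilon g\Sigma$ whose components all lie in translates of $X_a$. Type $b$ is defined in the same way. Let $\sigma_Y$ be $\mathcal H^d$ restricted to $Y$. Define $F^a_\sigma$ and $F^b_\sigma$ like $F_\sigma$, with $K$ replaced by $K\cdot\operatorname{dist}(\cdot,X_a)$ and $K\cdot\operatorname{dist}(\cdot,X_b)$.

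The kernel $K$ has compact support, and the components of $Y$ and of $T$ are isolated. So for $Y$ of type $a$, (13) gives a radius $r(Y)>0$ such that

$$F_{\sigma_Y}(x,r)=c_M,\qquad F^a_{\sigma_Y}(x,r)=0\qquad\text{for }x\in Y,\ r\le r(Y).\tag{14}$$

The same holds for type $b$, with $F^b$ in place of $F^a$.

**Lemma 3.9.** *Let $Y$ be a configuration, $0<r_0\le r(Y)$ and $\eta>0$. There is a configuration $Y'$ of the other type, contained in the $\eta$-neighbourhood of $Y$, with the following properties.*

*(i) The Prokhorov distance between $\sigma_{Y'}$ and $\sigma_Y$ is less than $\eta$.*

*(ii) There is a compact set $G\subset Y'$ such that $\sigma_{Y'}(Y'\setminus G)<\eta$ and $|F_{\sigma_{Y'}}(x,r)-c_M|<\eta$ for all $x\in G$ and $0<r\le r_0$.*

**Theorem 3.10.** *For every $p\ge2$ and $k\ge k_0$, the strictly convex $C^p$ norm of Theorem 3.8 admits a nonzero, finite, compactly supported, purely $k$-unrectifiable measure $\mu$ such that*

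$$\lim_{r\downarrow0}\frac{\mu(\xi+r\mathbb B)}{r^k}=1\qquad\text{for $\mu$-almost every }\xi.$$

*Proof of Theorem 3.10.* (a) *Construction.* We work in the space of finite measures on the closed $2$-neighbourhood of $\Sigma$, which is complete in the Prokhorov metric. Start with $Y_0=\Sigma$, $r_0=r(Y_0)$, and a closed ball $\mathcal B_0$ around $\sigma_{Y_0}$ that does not contain the zero measure.

Suppose that $Y_j$, a radius $r_j\le r(Y_j)$ and a closed ball $\mathcal B_j$ centred at $\sigma_{Y_j}$ are given. Apply Lemma 3.9 with $\eta\le2^{-j}$ smaller than the radius of $\mathcal B_j$, and call the result $Y_{j+1}$. Put $r_{j+1}=\min(r(Y_{j+1}),r_j/2)$, and let $*\in\{a,b\}$ be the type of $Y_{j+1}$. By (14) and continuity, the set $G$ has a bounded open neighbourhood $U_j$ such that $\sigma=\sigma_{Y_{j+1}}$ satisfies

$$\max_{\overline U_j\times[r_{j+1},r_j]}|F_\sigma-c_M|<2^{-j},\qquad\max_{\overline U_j}F^*_\sigma(\cdot,r_{j+1})<2^{-j},\qquad\sigma(X\setminus U_j)<2^{-j}.\tag{15}$$

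These conditions define a weakly open set of measures $\sigma$. Choose a closed ball $\mathcal B_{j+1}\subset\mathcal B_j$, centred at $\sigma_{Y_{j+1}}$ and of positive radius at most $2^{-j}$, on which they hold.

The balls $\mathcal B_j$ have a common point $\sigma\ne0$, which satisfies (15) for every $j$. By the Borel–Cantelli lemma, $\sigma$-almost every $x$ lies in all but finitely many $U_j$. The types alternate, so at every such $x$,

$$\lim_{r\downarrow0}F_\sigma(x,r)=c_M,\qquad\liminf_{r\downarrow0}F^a_\sigma(x,r)=\liminf_{r\downarrow0}F^b_\sigma(x,r)=0.\tag{16}$$

Let $\mu$ be the product of Lebesgue measure on $(0,1)^m$ and $\sigma/(\omega_mc_M)$. By (5) and (16), its $k$-density is one almost everywhere.

(b) *Unrectifiability.* Finite density implies $\mu\ll\mathcal H^k$ [12, Theorem 6.9]. Up to an $\mathcal H^k$-null set, a Lipschitz image of $\mathbb R^k$ is covered by countably many $k$-dimensional $C^1$ manifolds. So it suffices to show that $\mu(E)=0$ for every such manifold $E$.

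Suppose that $\mu(E)>0$. By the differentiation theorem for measures, at $\mu$-almost every $\xi=(s,x)\in E$ the measures $r^{-k}\mu(\xi+r\,\cdot)$ converge, as $r\downarrow0$, to a positive multiple of $\mathcal H^k$ on the tangent plane of $E$. Choose such a point with $s\in(0,1)^m$ at which (16) holds. The limit is invariant under translations in $\mathbb R^m$, so the tangent plane is $\mathbb R^m\times V'$ with $\dim V'=d$. Then $F_\sigma^a(x,r)$ converges to a positive multiple of

$$\int_{V'}K(y)\operatorname{dist}(y,X_a)\,d\mathcal H^d(y).$$

Since $K>0$ near the origin, (16) forces $V'\subset X_a$. In the same way $V'\subset X_b$. This contradicts $X_a\cap X_b=\{0\}$. ∎

**Remark 2** (On Hausdorff density one). The value one in Theorem 3.10 is only a normalization. We do not claim that $\mu$ is a restriction of the Hausdorff measure of the norm, so the theorem is compatible with [17].

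## 4 Discussion

Strict convexity together with any finite number of derivatives is not enough for Preiss's theorem. The step that breaks down is the rigidity of uniform measures that are flat at infinity, and it fails even for measures with real-analytic support.

Several cases lie outside the construction. It does not give a $C^\infty$ norm, because the excess in (10) comes from a singularity of finite order. It does not give a polytope norm, so it leaves the case of cubes studied in [9] unresolved. The unit spheres have vanishing curvature in some directions, and we have not estimated $k_0$ or $n_0$. It would be of interest to decide the $C^\infty$ case, and to find the least dimension of a counterexample for a given $p$.

---

# Supplement

Section A collects three auxiliary lemmas. Section B completes the proofs of the statements in Section 3.

## A Auxiliary lemmas

**Lemma A.1.** *Let Assumption 1 hold and $\omega\in[0,1)^2$. There is $\gamma_\omega>0$ such that, for $\operatorname{Re}z\ge1/4$ and $r\ge1$,*

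$$\sum_{n\in\mathbb Z^2}e^{2\pi i\omega\cdot n}e^{-z|n/r|^q}=\mathbf 1\{\omega=0\}\,\kappa z^{-2/q}r^2+\gamma_\omega zr^{-q}+O(|z|^Cr^{-2q}).$$

*The constants depend only on $q$ and $\omega$.*

*Proof of Lemma A.1.* We use the Fourier transform with kernel $e^{-2\pi ix\cdot\xi}$. Away from $\xi=0$, the transform of the tempered distribution $|x|^q$ on $\mathbb R^2$ is $-b_q|\xi|^{-q-2}$, where

$$b_q=-\pi^{-q-1}\,\frac{\Gamma(1+q/2)}{\Gamma(-q/2)}$$

(see [6, Section 2.4]). Since $q\equiv1\pmod4$, we have $\Gamma(-q/2)<0$, and so $b_q>0$.

Write $e^{-z|x|^q}=1-z|x|^q+R(x)$. For all $x\ne0$,

$$|\partial^\alpha R(x)|\le C_\alpha|z|^{C_\alpha}|x|^{2q-|\alpha|}.$$

This follows from Taylor's formula when $|x|\le1$, and from direct differentiation when $|x|\ge1$. Split $R$ by a smooth dyadic partition of unity. Integration by parts bounds the transform of the piece at scale $2^j$ by

$$C|z|^C2^{j(2q+2)}(1+2^j|\xi|)^{-2q-3}.$$

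Summing over $j\in\mathbb Z$, we find that the transform of $e^{-z|x|^q}$ equals $b_qz|\xi|^{-q-2}+O(|z|^C|\xi|^{-2q-2})$ for $\xi\neq0$. At $\xi=0$ it equals $\kappa z^{-2/q}$. Poisson summation gives the claim, with $\gamma_\omega=b_q\sum_{\xi\in\mathbb Z^2,\,\xi\ne\omega}|\xi-\omega|^{-q-2}$. ∎

**Lemma A.2.** *If $\Phi$ is balanced at $u$, then $\Phi(u,\cdot)$ has exactly one zero $\theta(u)$ in $I$. The implicit function through this zero satisfies $|\theta-1|,|\theta'|,|\theta''|\le1/200$ at $u$.*

*Proof of Lemma A.2.* Let $\varepsilon=1/2000$. Since $-\partial_\vartheta\Phi\ge\lambda$, there is a unique zero, and $|\theta-1|\le\varepsilon\lambda^2/\Lambda^2$. By the mean value theorem in $\vartheta$, both $|\Phi_u|$ and $|\Phi_{uu}|$ are at most $2\varepsilon\lambda^2/\Lambda$ at this zero. Hence $|\theta'|\le2\varepsilon\lambda/\Lambda$ and

$$|\theta''|\le\lambda^{-1}\big|\Phi_{uu}+2\Phi_{u\vartheta}\theta'+\Phi_{\vartheta\vartheta}\theta'^2\big|\le2\varepsilon+4\varepsilon+4\varepsilon^2\le1/200.\qquad∎$$

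**Lemma A.3.** *For large $M\le\infty$ there are functions $W_M$ such that*

$$\chi_M(t)=\int_{\mathbb R}W_M(y)\,e^{-(1/2+iy)t}\,dy\qquad(t\ge0).$$

*For every fixed $C$, the integral $\int(1+|y|)^C|W_\infty|\,dy$ is finite, and $\int(1+|y|)^C|W_M-W_\infty|\,dy\to0$ as $M\to\infty$.*

*Proof of Lemma A.3.* For $t\ge0$ and $M\ge4j$,

$$|\chi_M^{(j)}(t)|\le\chi_M(t)^{3/4}\le e^{-3t/4}.\tag{S1}$$

By dominated convergence, each derivative of $h(t)e^{t/2}\chi_M(t)$ converges in $L^1(\mathbb R)$ to the corresponding derivative of the Schwartz function $h(t)e^{-t/2}$. Take $W_M(y)=(2\pi)^{-1}\int h(t)e^{t/2}\chi_M(t)e^{iyt}dt$ and apply Fourier inversion. ∎

## B Proofs

### B.1 Lemma 3.3

Put $\delta_n=(|n|^{4q}+D_\vartheta^{2q})^{1/4}-|n|^q\ge0$. Each $\vartheta$-derivative of $D_\vartheta$ is at most $CD_\vartheta$, and so

$$|\partial_\vartheta^j\delta_n|\le C_j\rho^q(1+|n|)^{-3q}\qquad(j\ge0).$$

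Let $\zeta=zr^{-q}$ with $\operatorname{Re}z\ge1/4$. Then

$$e^{-\zeta(|n|^q+\delta_n)}-e^{-\zeta|n|^q}+\zeta\delta_n=\zeta\delta_n\int_0^1\big(1-e^{-\zeta(|n|^q+t\delta_n)}\big)dt.$$

Recall that $|1-e^{-x}|\le|x|$ when $\operatorname{Re}x\ge0$. Hence the right side and each of its $\vartheta$-derivatives is bounded by $C|z|^Cr^{-2q}(1+|n|)^{-2q}$, which is summable in $n$. Take expectations, sum over $n$ and apply Lemma A.1. This gives

$$f_\omega=\mathbf 1\{\omega=0\}\,\kappa\zeta^{-2/q}+\Big(\gamma_\omega-\sum_ne^{2\pi i\omega\cdot n}\,\mathbb E\delta_n\Big)\zeta+O(|z|^Cr^{-2q}),$$

with the same bound for the $\vartheta$-derivatives of the remainder.

The remainder is a holomorphic function of $\zeta$, and $\partial_u=-qz\partial_z$ on functions of $\zeta$. So Cauchy's estimates give the same bound for its $u$-derivatives when $\operatorname{Re}z\ge1/2$. This proves (9) with

$$\gamma(\vartheta)=\gamma_0-\sum_n\mathbb E\delta_n.$$

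We have $\gamma'<0$, because $\partial_\vartheta\delta_n\ge0$ with strict inequality when $\epsilon=1$. Finally, $f_\omega=O^*(r^{-q})$ for $\omega\ne0$, and substitution in (7) gives (10). ∎

### B.2 Lemma 3.4

It remains to prove (ii), (iii) and the last claim of (i). Each $P_n$ is positive and has negative $\vartheta$-derivative, so $\partial_\vartheta\phi<0$. The expansion in (ii) follows from (10). It also shows that $\partial_u\phi(u,1)<0$ for large positive $u$.

Now let $r\le1$. The function $E$ in (12) and its $u$-derivatives are bounded by $Cr^{-C}e^{-r^{-q}}$. The function $t$ and its $u$-derivatives are bounded by $Cr^{-C}e^{-2^{q/2}S}$, and

$$\partial_ut=16\pi\kappa^{-1}\rho^2r^{-2}e^{-2^{q/2}S}.$$

Since $2^{q/2}S\le2^{-q}r^{-q}$, the term $\partial_ut$ dominates $\partial_uE$ as $r\downarrow0$. So $\partial_u\phi(u,1)<0$ for large negative $u$. Since $\sqrt2>1.4$, the same bounds give the expansion of $\phi(u,1)$ in (iii).

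For $\vartheta\in I$, the event $\{\epsilon=0,\ D_\vartheta\le r^2\}$ shows that $P_0\ge cr^2$. Thus $A\ge c$. The sum $\sum_{\mathcal L}P_nP_{n'}$ and each of its $(u,\vartheta)$-derivatives is bounded by a constant. So each derivative of $\phi$ is bounded by $Cr^{-C}$.

On the event $\{\epsilon=1,\ U\le0.01\}$ we have $D_\vartheta\le(2.04\rho)^2$. Therefore $-\partial_\vartheta P_0\ge cr^{-q}e^{-1.02^qS}$, and

$$-\partial_\vartheta\phi\ge c\,P_0\,(-\partial_\vartheta P_0)\ge c\,e^{-1.02^qS}.\qquad∎$$

### B.3 Lemma 3.6

Write $\phi(u)=\phi(u,1)$ and $g(t)=\log2-\log(1+\exp(-e^{-t}))$. By (8), the function to be balanced is

$$\Phi(u,\vartheta)=\frac1J\sum_i\phi(u-v_i,\vartheta)-\frac1J\sum_lg\big(q_l(u-u_l)\big).$$

The function $g$ decreases from $\log2$ to $0$. It satisfies $|g'(t)|\le\min(1,e^{-t}/2)$ and

$$g(t)=\tfrac12e^{-t}+O^*(e^{-2t})\quad(t\ge0),\qquad g(t)=\log2+O^*\big(\exp(-e^{-t}/2)\big)\quad(t\le0).\tag{S2}$$

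**(a) The scales.** By Lemma 3.4, $\phi$ is strictly decreasing on each component of $\{|u|\ge t_0\}$ for some $t_0\ge1$, and it lies strictly between its limits at $\pm\infty$. Choose $t_1>t_0$ with

$$\phi(t_1)<\min_{[-t_0,t_0]}\phi,\qquad\phi(-t_1)>\max_{[-t_0,t_0]}\phi,$$

and put $\Delta=2t_1$. For every $u$, either $u\ge t_1$ or $u-\Delta\le-t_1$. In both cases $\phi(u)<\phi(u-\Delta)$. Hence

$$\bar\phi(u)=\frac1\Delta\int_0^\Delta\phi(u-v)\,dv$$

satisfies $\bar\phi'<0$ on $\mathbb R$. Also $\bar\phi=\bar\gamma e^{-Qu}+O^*(e^{-(Q+q)u})$ for $u\ge0$, with $\bar\gamma>0$. We set $v_i=(i-1)\Delta/J$.

**(b) Reduction to an approximation problem.** The second sum in $\Phi$ does not involve $\vartheta$. At least a fraction $0.02/\Delta$ of the $v_i$ lie in $[0,0.02]$, and $1.02e^{0.02}<1.05$. By Lemma 3.4, the first two conditions of Definition 3.5 therefore hold with

$$(\lambda,\Lambda)=(ce^{-Qu},\,Ce^{-Qu})\quad(u\ge0),\qquad(\lambda,\Lambda)=(ce^{-1.05^qS},\,Ce^{C|u|})\quad(u<0).$$

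These constants depend neither on $J$ nor on the labels.

Let $W(u)=e^{-Qu}$ for $u\ge0$ and $W(u)=e^{-1.3^qS(u)}$ for $u<0$. Define

$$\|f\|_W=\max_{j\le2}\,\sup_u\frac{|f^{(j)}(u)|}{W(u)}.$$

Since $q\ge9$, we have $1.3^q>3\cdot1.05^q$, and so $W\le C\lambda^3/\Lambda^2$. It thus suffices to make $\|\Phi(\cdot,1)\|_W$ arbitrarily small.

By Lemma 3.4, $\|\phi'(\cdot-v)\|_W\le C$ for $v\in[0,\Delta]$. Hence

$$\Big\|\frac1J\sum_i\phi(\cdot-v_i)-\bar\phi\Big\|_W\le\frac CJ.\tag{S3}$$

It remains to approximate $\bar\phi$ by the second sum in $\Phi$.

**(c) Labels with exponent $Q$.** Fix $\delta\in(0,1)$. By Lemma 3.4(iii), (S2) and $Q>q$, there is $u_-<-1$ with the following property. On $(-\infty,u_-+1]$, the functions

$$\bar\phi-\ell\log2\qquad\text{and}\qquad g(Q(\cdot-u_0))-\log2,$$

and their first two derivatives, are bounded by $\delta W$, for every $u_0\ge0$. Put

$$\alpha=2(1-\delta)\bar\gamma e^{-Qu_0},\qquad\psi(u)=\bar\phi(u)-\alpha\,g(Q(u-u_0)).$$

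The derivative of the subtracted term is bounded by $\min(\alpha Q,(1-\delta)\bar\gamma Qe^{-Qu})$. The second bound is less than $|\bar\phi'|$ to the right of a point that does not depend on $u_0$. For large $u_0$, the first bound is less than $|\bar\phi'|$ on the remaining compact part of $[u_-,\infty)$.

We can therefore fix $u_0$ so that $\alpha<1$ is rational, $\psi$ is decreasing on $[u_-,\infty)$, and

$$\psi(u_-)<\psi(-\infty)=(\ell-\alpha)\log2.$$

By (S2), $\psi=\delta\bar\gamma e^{-Qu}+O^*(e^{-(Q+q)u})$ for $u\ge0$. Define

$$\tilde\psi(u)=h(u_+-u)\Big\{\psi(-\infty)+h(u-u_--1)\big[\psi(u)-\psi(-\infty)\big]\Big\}.$$

This function is smooth and nonincreasing. It equals $\psi(-\infty)$ for $u\le u_-$ and vanishes for $u\ge u_++1$. For large $u_+$ we have $\|\psi-\tilde\psi\|_W\le C\delta$, with $C$ independent of $\delta$.

**(d) The other labels.** The measure $d\nu=-\tilde\psi'(v)\,dv/\log2$ is nonnegative, is supported in $[u_-,u_++1]$, and has mass $\ell-\alpha$. The function

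$$\psi_*(u)=\int g\big(q_*(u-v)\big)\,d\nu(v)$$

is the convolution of $\tilde\psi$ with the probability density $-q_*g'(q_*\,\cdot)/\log2$. As $q_*\to\infty$, it converges to $\tilde\psi$ uniformly, together with its derivatives.

At distance $t\ge1$ from $[u_-,u_++1]$, (S2) bounds $\psi_*-\tilde\psi$ and its first two derivatives by $Cq_*^2e^{-q_*t}$ on the right, and by $Cq_*^2\exp(-e^{q_*t}/2)$ on the left. Hence $\|\psi_*-\tilde\psi\|_W\to0$. Fix $q_*\ge Q+q$ for which this norm is at most $\delta$.

Finally, let $J\to\infty$ through integers for which $\alpha J$ is an integer. Give $\alpha J$ labels the parameters $(u_l,q_l)=(u_0,Q)$. Give the other $(\ell-\alpha)J$ labels the exponent $q_*$, and positions $u_l\in[u_-,u_++1]$ whose counting measure, divided by $J$, converges weakly to $\nu$.

The map $v\mapsto g(q_*(\cdot-v))$ is Lipschitz on this interval for the distance given by $\|\cdot\|_W$. So the contribution of the latter labels converges to $\psi_*$ in that distance. Together with (S3), this gives $\limsup_J\|\Phi(\cdot,1)\|_W\le C\delta$. Since $\delta$ is arbitrary, the lemma follows. ∎

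### B.4 Lemma 3.7

In part (a), all constants are independent of $M\ge12$.

**(a) Small radii.** Let $r\le1$ and write $\Psi_r=\Psi^\vartheta((y-x)/r)$. Each $(u,\vartheta)$-derivative of $\Psi_r$ is bounded by $C\Psi_r$. By (S1), the derivatives of $\chi_M(\Psi_r)$ of order at most three are bounded by

$$C\chi_M(\Psi_r)^{1/2}e^{-\Psi_r/8}.\tag{S4}$$

The integrals of $e^{-\Psi_r/8}$ over $T$ and over $x+V$ are bounded for $r\le1$. So the derivatives of $F_M$ of order at most three are bounded by $\Lambda=Cr^{-d}$.

Put $Z(u)=\chi_M(1.05^qS(u))\le e^{-S(u)}$. We first bound $-\partial_\vartheta F_M$ from below. Consider the points $y$ in the cell of $x$ that have the same labels as $x$ and satisfy the following two conditions.

- The coordinate $b_{11}$ of $y$ lies on the other sphere of $\beta$, and the coordinates $b_{11}'$ of $x$ and $y$ differ by at most $0.2\rho$.
- Every other coordinate $b_{ij}$ of $y$ is within distance $r$ of that of $x$.

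For small $r$, these points have $\tau$-measure at least $cr^{d-2}$. They satisfy $\partial_\vartheta\Psi_r\ge1$ and $\Psi_r\le1.02^qS+2J\le1.05^qS$. Since $-\chi_M'\ge\chi_M$ and $\partial_\vartheta\Psi_r\ge0$ everywhere, we obtain

$$-\partial_\vartheta F_M\ge\lambda:=cZ.$$

Next we compare $F_M(u,1)$ with $c_M$. Consider the points $y$ in the cell of $x$ that have the same labels as $x$. On this set, the squared distances between the coordinates $b_{ij}$ of $y$ and of $x$ are distributed as $\pi^{2J}$ times Lebesgue measure on $\prod_{i,j}[0,8\rho^2e^{2v_i}]$. The variables $|a_{ij}|^2$ have the same distribution on the polydisc

$$\{|a_{ij}|\le\sqrt8\rho e^{v_i}\text{ for all }i,j\}\subset V.$$

These two contributions to $F_M(u,1)-c_M$ cancel exactly.

On the rest of $T$ and of $V$, we have $\Psi_r\ge2^{q/2}S$ when $r$ is small. For other cells this uses $\sqrt8\rho\le1$, and for other labels it uses $q_l>q$. Bernoulli's inequality gives $\chi_M(10t)\le\chi_M(t)^{10}$, and $2^{q/2}\ge10\cdot1.05^q$ for $q\ge9$. So (S4) yields

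$$\big|\partial_u^j\big(F_M(u,1)-c_M\big)\big|\le Cr^{-d}\chi_M(2^{q/2}S)^{1/2}\le Cr^{-d}Z^5\qquad(j\le2).\tag{S5}$$

The ratio of this bound to $\lambda^3/\Lambda^2$ is at most $Cr^{-3d}e^{-2S}$, which tends to zero with $r$. Hence there is $u_*<0$, independent of $M$, such that $F_M-c_M$ is balanced at every $u\le u_*+1$ with $Z(u)>0$. At these points, define $\theta(u)$ by Lemma A.2.

Where $Z(u)=0$, put $\theta(u)=1$. By the first inequality in (S5), $F_M(u,1)=c_M$ on a neighbourhood of this set. By uniqueness of the zero, $\theta=1$ on that neighbourhood. Thus, for large $M$, the function $\theta$ is $C^p$ on $(-\infty,u_*+1]$ and satisfies the bounds of Assumption 3(i) there.

**(b) Large radii.** Let $u\ge u_*$ and $z=1/2+iy$. Apply (10) to the $i$th factor of (8), with $ze^{q(v_i-u_*)}$ in place of $z$ and $e^{u-u_*}$ in place of $r$. Expand the label factors by Taylor's formula. By Assumption 2(ii),

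$$e^{Qu}\big(H_z(u,\vartheta)-1\big)=\alpha_z(\vartheta)+O^*(e^{-qu}),$$

where $\alpha_z$ and its derivatives are bounded by $C|z|^C$. By Lemmas 3.2 and A.3,

$$G_M(u,\vartheta):=e^{Qu}(F_M-c_M)=\int W_M(y)\,(\kappa z^{-2/q})^{2J}\,e^{Qu}(H_z-1)\,dy.$$

This has two consequences. First, for large $M$, the function $G_M$ is the sum of a smooth function of $\vartheta$ and a remainder that is $O(e^{-qu})$ together with its derivatives of order at most $p+3$. Second, $G_M\to G_\infty$ uniformly on $[u_*,\infty)\times I$, together with the derivatives of order at most three, and these derivatives are bounded.

Now $G_\infty=\kappa^{2J}e^{Qu}(H_1-1)$, and Lemma 3.4(ii) gives $\partial_\vartheta G_\infty\le-c$ on $[u_*,\infty)\times I$. By Lemmas 3.6 and A.2, the zero $\theta_\infty(u)$ of $G_\infty(u,\cdot)$ satisfies

$$|\theta_\infty-1|,\ |\theta_\infty'|,\ |\theta_\infty''|\le1/200.$$

So for large $M$, the function $G_M(u,\cdot)$ has a unique zero $\theta(u)\in I$ for each $u\ge u_*$. By implicit differentiation, $\theta\to\theta_\infty$ uniformly, together with two derivatives, as $M\to\infty$. This gives Assumption 3(i) on $[u_*,\infty)$ for large $M$.

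Moreover, $\theta'=-\partial_uG_M/\partial_\vartheta G_M$. The numerator and its derivatives of order less than $p$ are $O(e^{-qu})$, and the denominator is bounded away from zero. Differentiating $p-1$ more times gives Assumption 3(ii). On $[u_*,u_*+1]$, the two definitions of $\theta$ agree by uniqueness. ∎

### B.5 Lemma 3.9

The kernel $K$ is Lipschitz and is supported in some ball $B(0,R)$. The set $Y$ is a compact smooth manifold, so $\sigma_Y(B(x,r))\le Cr^d$. We choose small parameters $t$, $\delta$ and $\varepsilon$, in this order. The constants below depend only on $Y$ and $K$.

**(a) Flattening.** By averaging over translations, we can choose a cubic grid of side $\delta$ in $X$ whose hyperplanes are $\sigma_Y$-null and whose closed $4t\delta$-neighbourhood has $\sigma_Y$-measure at most $Ct$. Let $Y_j$ be the nonempty intersections of $Y$ with the open cubes.

Let $\pi_j$ be the orthogonal projection onto the affine tangent plane at a point of $Y_j$, followed by a translation of length at most $\delta^2$. Denote the image plane by $\Pi_j$. Since $\dim X>2d$, generic translations make the planes $\Pi_j$ pairwise disjoint.

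For small $\delta$, the map $\pi_j$ is a diffeomorphism on a neighbourhood of $\overline{Y_j}$ in $Y$. It moves points of $Y_j$ by at most $C\delta^2$ and has Jacobian $1+O(\delta)$. The sets $\Omega_j=\pi_j(Y_j)$ have null boundary in $\Pi_j$. Let $\tilde\sigma$ be $\mathcal H^d$ restricted to their union.

Then $\tilde\sigma\to\sigma_Y$ weakly as $\delta\to0$. For $x\in Y_j$ and $t\delta/R\le r\le r_0$, (14) gives

$$|F_{\tilde\sigma}(\pi_jx,r)-c_M|=|F_{\tilde\sigma}(\pi_jx,r)-F_{\sigma_Y}(x,r)|\le C\Big(\frac{\delta^2}r+\delta\Big)\le\frac{C\delta}t.\tag{S6}$$

Call $\pi_jx$ *interior* if $x\in Y_j$ is farther than $4t\delta$ from the grid. For small $\delta$, the ball of radius $3t\delta$ around an interior point of $\Omega_j$ meets $\Pi_j$ only inside $\Omega_j$, and it meets no other $\Omega_i$. The closure of the set of non-interior points has $\mathcal H^d$-measure at most $Ct$.

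**(b) Replacement.** Write $\Pi_j=o_j+g_jV$ with $g_j\in\mathcal O$, and set

$$Y'=\bigcup_j\ \bigcup_{y\in\Omega_j\cap(o_j+\varepsilon g_j\mathcal G)}(y+\varepsilon g_j\Sigma).$$

The closures of the $\Omega_j$ are disjoint, so for small $\varepsilon$ the cells in this union are disjoint. Since $V\subset X_a$ and the components of $\Sigma$ are parallel to $X_b$, the set $Y'$ is a configuration of the other type. By (4), $\sigma_{Y'}\to\tilde\sigma$ weakly as $\varepsilon\to0$.

Let $G$ be the union of the cells whose lattice point $y$ is interior. Then

$$\limsup_{\varepsilon\to0}\sigma_{Y'}(Y'\setminus G)\le Ct.$$

For small $\varepsilon$ and $x\in G$, the set $Y'$ coincides in $B(x,t\delta)$ with $o_j+\varepsilon g_jT$ for the relevant $j$. So (13) gives $F_{\sigma_{Y'}}(x,r)=c_M$ for $r\le t\delta/R$.

For $t\delta/R\le r\le r_0$, weak convergence gives $F_{\sigma_{Y'}}\to F_{\tilde\sigma}$ uniformly on compact sets. Each point of $G$ is within $C\varepsilon$ of some $\Omega_j$. By (S6), therefore, $|F_{\sigma_{Y'}}-c_M|\le C\delta/t+o(1)$ on $G$ for these radii, as $\varepsilon\to0$.

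Taking $t$, then $\delta$, then $\varepsilon$ sufficiently small proves the lemma. ∎
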